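# Bandwidth versus local density: the exponent is two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bandwidth of an $n$-vertex graph is at most $O(\log^2 n)$ times its local density, and we construct graphs for which the ratio is $\Omega(\log^2 n/\log\log n)$. The best previous bounds were $O(\log^{3.5}n)$ and $\Omega(\log n)$. The proof gives a deterministic $O(\log^2 n)$-approximation algorithm for bandwidth. The same method shows that every set of $N^d$ points of $\mathbb Z^d$ has a bijection onto $\{1,\dots,N\}^d$ with Lipschitz constant $O(\log^{1+1/d}N)$. This proves the conjectured polylogarithmic upper bound in Feige's grid problem.

## 1. Introduction

The *bandwidth* $\operatorname{bw}(G)$ of a graph is the minimum, over injections $\pi:V(G)\to\mathbb Z$, of $\max_{uv\in E(G)}|\pi(u)-\pi(v)|$. Its classical lower bound is the *local density*
$$\beta(G)=\max_H\left\lceil\frac{|V(H)|-1}{\operatorname{diam}H}\right\rceil,$$
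where $H$ ranges over connected subgraphs with at least one edge.

Hung, Sysło, Weaver and West [HSWW] proved that $\operatorname{bw}=\beta$ for block caterpillars. They also showed that equality can fail for block graphs of diameter 3 and for trees of diameter 4. We study how far apart the two parameters can be in general.

### Previous results

To my knowledge, the best known bounds for $n$-vertex graphs are the following.

* **Upper bounds.** Feige [Fe] proved $\operatorname{bw}=O(\beta\log^{3.5}n\sqrt{\log\log n})$. The embeddings of Krauthgamer, Lee, Mendel and Naor [KLMN] improve this to $O(\beta\log^{3.5}n)$. Rao [Ra] obtained $O(\beta\log^3n)$ for planar graphs, and Gupta [Gu] obtained $O(\beta\log^{2.5}n)$ for trees. Gupta, Krauthgamer and Lee [GKL] proved $O(\beta^{1.5}\log^2n)$.
* **Lower bounds.** The ratio $\operatorname{bw}/\beta$ is $\Omega(\log n)$ for Chvátalová's trees [Ch] and for bounded-degree expanders.
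* **Approximation.** The best polynomial-time ratio is $\log^3 n$ times a power of $\log\log n$, obtained by semidefinite programming (Dunagan and Vempala [DV]; see also Lee [Le]). Every constant ratio is NP-hard to achieve [DFU]. Chudnovsky, Lokshtanov and Nevo [CLN] recently gave a parameterized approximation whose ratio is doubly exponential in the bandwidth.

### New results

**Theorem 1.** Every $n$-vertex graph $G$ with at least one edge satisfies
$$\operatorname{bw}(G)=O\Big(\beta(G)\,\log n\,\log\frac{2n}{\beta(G)}\Big).$$
Such a layout can be found in deterministic polynomial time. In particular, bandwidth has an $O(\log^2n)$-approximation algorithm.

**Theorem 2.** For every sufficiently large $n$ there is a connected $n$-vertex graph $G$ of maximum degree 3 with
$$\operatorname{bw}(G)=\Omega\Big(\beta(G)\,\frac{\log^2n}{\log\log n}\Big).$$

Thus the largest possible ratio $\operatorname{bw}/\beta$ is $(\log n)^{2-o(1)}$, and it is determined up to a factor $O(\log\log n)$. Theorem 1 improves the known bound even for trees.

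The upper bound extends to every dimension. Say that a finite metric space has *growth $(D,d)$* if distinct points are at distance at least 1, and all closed balls satisfy $|B(v,r)|\le Dr^d$ for real $r\ge1$.

**Theorem 3.** Fix an integer $d\geq 1$. Let $V$ be a metric space with $n\ge2$ points and growth $(D,d)$.

(a) There is an injection $V\to\mathbb Z^d$ with Lipschitz constant $O_d(D^{1/d}\log^{1+1/d}n)$. For graph metrics it can be found in deterministic polynomial time.

(b) If $n=N^d$, there is a bijection $V\to\{1,\dots,N\}^d$ satisfying a bound of the same order.

Motivated by bandwidth, Feige asked whether every set of $N^d$ lattice points has an $O(1)$-Lipschitz bijection onto $\{1,\dots,N\}^d$. Dymond, Kaluža and Kopecká [DKK] showed that the answer is no for $d\ge2$. Dymond [Dy] notes that only the trivial upper bound $O(N)$ was available. He proves a polylogarithmic bound for random sets, as evidence for the conjecture that one holds for all sets. Subsets of $\mathbb Z^d$ have growth $(3^d,d)$, so Theorem 3(b) proves this conjecture.

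**Corollary 4.** For $N\geq2$, every set of $N^d$ points of $\mathbb Z^d$ has a bijection onto $\{1,\dots,N\}^d$ with Lipschitz constant $O_d(\log^{1+1/d}N)$.

### Method and credit

The earlier polylogarithmic bounds map the graph randomly to a line and estimate the most crowded interval by a tail bound. We use a random map only as a fractional solution. We then fix its random choices one scale at a time by discrepancy rounding. Each scale changes the load of every point by only $O(D)$, however large that load already is.

The partitions in Section 2 are a deterministic, weighted variant of those of Abraham, Bartal and Neiman [ABN]. They use region growing [LR] and the telescoping of volume ratios from [KLMN, ABN]. The rounding lemma is the Beck–Fiala argument [BF]. Section 5 uses a construction of Rivière and Ye [RY] followed by Hall's theorem, as in [Dy]; the matching step goes back to [Mc]. The lower bound replaces the hairs of a Cantor comb [CS, DL] by subdivided expanders.

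**Notation.** Logarithms are to base 2, and $\mathbb R^d$ carries the maximum norm. We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $d$. In Sections 2–5, $V$ has $n\ge2$ points and growth $(D,d)$, and $J\ge1$ is an integer.

## 2. Partitions at all scales

For a weight function $w$, write $w(S)=\sum_{v\in S}w(v)$.

**Lemma 5.** Let $w:V\to[1,\infty)$ and $R,\varepsilon>0$. Let $q(v)$ be the least positive integer with
$$(1+\varepsilon)^{q(v)}\ge\frac{2w(B(v,R))}{w(B(v,R/4))}.$$
There are a partition $\mathcal P$ of $V$ and a function $\varphi:V\to[0,1]$ with the following properties.

1. Each part lies in a ball of radius $R$.
2. Given any numbers $a_C\in[0,2R]$ for $C\in\mathcal P$, set $h(v)=a_C\varphi(v)$ for $v\in C$. Then
$$|h(u)-h(v)|\le8\max\{q(u),q(v)\}\operatorname{dist}(u,v).$$
3. The set $Z=\{v:\varphi(v)<1\}$ satisfies $w(Z\cap B(v,r))\le2\varepsilon\, w(B(v,r+2R))$ for all $v$ and all $r\geq0$.

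*Proof.* We create the parts one at a time. Let $W$ be the set of points not yet assigned, and choose $c\in W$ minimizing $q(c)$. Put $\delta=R/(4q(c))$. For $0\le i\le q(c)$, put
$$r_i=R/2+2i\delta,\qquad m_i=w(B(c,R/4))+w(W\cap B(c,r_i)).$$
Since $r_{q(c)}=R$, we have $m_{q(c)}\le(1+\varepsilon)^{q(c)}m_0$. Hence $m_{i+1}\le(1+\varepsilon)m_i$ for some $i<q(c)$.

Create the part $C=W\cap B(c,r_i+\delta)$, with centre $c$ and width $\delta_C=\delta$. Its *annulus* is
$$A_C=\{v\in W:r_i<\operatorname{dist}(c,v)\le r_{i+1}\}.$$
By the choice of $i$,
$$w(A_C)\le\varepsilon\big(w(B(c,R/4))+w(C)\big).\tag{1}$$
Remove $C$ from $W$ and repeat. Property 1 is clear. The widths never increase during this process. The centres are more than $R/2$ apart, so the balls $B(c,R/4)$ are pairwise disjoint.

For $v\in C$ define
$$\varphi(v)=\min\{1,\operatorname{dist}(v,V\setminus C)/\delta_C\},$$
with $\varphi=1$ if $C=V$. The choice of centre gives $1/\delta_C\le4q(v)/R$ for all $v\in C$. This proves property 2 for points in the same part. If $u,v$ lie in different parts, then $0\le h(u)\le8q(u)\operatorname{dist}(u,v)$, and likewise for $v$. Property 2 follows again.

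Suppose $v\in C\cap Z$. Choose $x\notin C$ with $\operatorname{dist}(v,x)<\delta_C$, and let $C'$ be the earlier of the parts containing $v$ and $x$. When $C'$ was created, both points were in $W$, and exactly one lay in the ball defining $C'$. Since $\operatorname{dist}(v,x)<\delta_{C'}$, we get $v\in A_{C'}$. Thus the annuli cover $Z$.

Finally, if $A_C$ meets a ball $B(v,r)$, then both $C$ and $B(c,R/4)$ lie in $B(v,r+2R)$. Summing (1) over these parts proves property 3. ∎

Fix $\varepsilon=4^{-d-1}$ and start with $w_1\equiv1$. For $j=1,\dots,J$, apply Lemma 5 with $w=w_j$ and $R=2^j$, obtaining $\mathcal P_j,\varphi_j,q_j$. Call $v$ *padded at level $j$* if $\varphi_j(v)=1$, and set
$$w_{j+1}(v)=\begin{cases}1&\text{if $v$ is padded at level $j$},\\4^dw_j(v)&\text{otherwise.}\end{cases}$$
Declare every point padded at level 0. If $i$ is the largest level below $j$ at which $v$ is padded, then
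$$w_j(v)=4^{d(j-1-i)}.\tag{2}$$

Individual weights can be large, but for $1\le j\le J+1$ we have
$$w_j(B(v,r))\le2\,|B(v,r+2^{j+1})|.\tag{3}$$
This holds for $j=1$. Property 3 and induction give
$$w_{j+1}(B(v,r))\le|B(v,r)|+\tfrac12w_j(B(v,r+2^{j+1}))\le2|B(v,r+2^{j+2})|.$$

In particular,
$$w_j(V)\le2n,\qquad w_j(C)\lesssim D2^{jd}\quad(C\in\mathcal P_j).\tag{4}$$
By property 3, at most $4\varepsilon n\le n/4$ points are unpadded at any one level.

Also, (3) and $w_j\ge1$ give
$$q_j(v)\lesssim1+\log\frac{|B(v,2^{j+2})|}{|B(v,2^{j-2})|}.$$
The logarithms telescope, so
$$\sum_{j=1}^Jq_j(v)\lesssim J+\log n\qquad\text{for every }v.\tag{5}$$

## 3. Rounding smooth distributions

**Lemma 6.** Let $X_1,\dots,X_m$ be finitely supported random vectors in $\mathbb R^p$, with $\|X_i\|_1\le t$ always. There are vectors $x_i\in\operatorname{supp}X_i$ such that
$$\Big\|\sum_i(x_i-\mathbb EX_i)\Big\|_\infty\le2t.$$

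*Proof.* Start with variables $z_{i,x}=\Pr(X_i=x)$. Call a variable *floating* if it lies in $(0,1)$, and freeze all others. Call a coordinate $k$ *active* if $\sum|x_k|>2t$, where the sum is over the floating variables $z_{i,x}$.

Suppose that $F>0$ variables are floating. Then fewer than $F/2$ coordinates are active. We preserve the equations $\sum_xz_{i,x}=1$, and the value of $\sum_{i,x}z_{i,x}x_k$ for each active $k$. An index $i$ with a floating variable has at least two, so fewer than $F$ equations constrain the floating variables. We can therefore move along a line of solutions until another variable reaches 0 or 1.

Repeat until no variable floats. This selects one vector for each $i$. A coordinate of the sum does not change while it is active. Once inactive, it stays inactive and changes by at most $2t$ in total. ∎

For rational data this takes polynomial time. At each step, move to a vertex of the polytope defined by the current equations, the frozen values and $0\le z\le1$. All these equations retain their original right-hand sides, so bit lengths stay polynomial.

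We will apply Lemma 6 in coordinates in which well-spread distributions have small $\ell_1$ norm. Put
$$\Omega=\{0,\dots,2^{J+2}-1\}^d,$$
and extend functions on $\Omega$ by zero to $\mathbb Z^d$. For $s$ a power of two, a *dyadic cube of side $s$* is a set $sz+\{0,\dots,s-1\}^d$ with $z\in\mathbb Z^d$. Let $E_sg(x)$ be the average of $g$ on the dyadic cube of side $s$ containing $x$.

Call a probability mass function *$\sigma$-smooth* if it is the law of $U+U'+X$, where the three terms are independent, $U,U'$ are uniform on $\{0,\dots,\sigma-1\}^d$, and $X$ takes values in $\mathbb Z^d$. Every law on $\mathbb Z^d$ is 1-smooth.

**Lemma 7.** For each $R\in\{2,4,\dots,2^J\}$ there is a linear map $T_R$ on $\mathbb R^\Omega$, with $O_d(|\Omega|)$ real coordinates, such that:

(a) if $p$ is a $\sigma$-smooth law on $\Omega$ and $\sigma\le R$, then $\|T_Rp\|_1\lesssim(R/\sigma^2)^d$;

(b) $\|g\|_\infty\lesssim\|T_Rg\|_\infty$ for every $g$;

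(c) for every $g$ and $s=1,2,4,\dots,2^{J+1}$,
$$\|E_sg-E_{2s}g\|_\infty\lesssim\min\{s/R,R/s\}^{1/2}\,\|T_Rg\|_\infty.$$

Part (c) is needed only in Section 5.

*Proof.* **One dimension.** For $g:\mathbb Z\to\mathbb R$, let $Sg$ list the following weighted Faber–Schauder coefficients:

* the values $g(x)$ for $x\in R\mathbb Z$;
* the values $\sqrt{R/s}\;c_{s,x}(g)$ for $s=1,2,4,\dots,R/2$ and $x$ an odd multiple of $s$, where
$$c_{s,x}(g)=g(x)-\tfrac12\big(g(x-s)+g(x+s)\big).$$

Let $\tau=\|Sg\|_\infty$, and let $g_s$ be the piecewise linear interpolant of $g$ on $s\mathbb Z$. On the integers,
$$g=g_R+\sum_{s<R}(g_s-g_{2s}).$$
The difference $g_s-g_{2s}$ vanishes at even multiples of $s$ and equals $c_{s,x}(g)$ at each odd multiple $x$. So the term of index $s\le R$ is bounded by $\tau\sqrt{s/R}$ and has Lipschitz constant at most $(2\tau/s)\sqrt{s/R}$. Summing geometric series gives
$$\|g\|_\infty\lesssim\tau,\tag{6}$$
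$$|g(x)-g(y)|\le2\tau\sum_{s\le R}\sqrt{\frac sR}\,\min\Big\{1,\frac{|x-y|}s\Big\}\lesssim\tau\sqrt{\frac{|x-y|}R}.\tag{7}$$

Now let $p$ be an integer translate of the law of $U+U'$. Since $\sigma\le R$, conditioning on $U'$ shows that $\sum_{x\in R\mathbb Z}p(x)\le1/\sigma$.

Write $\Delta^2p(x)=p(x+1)-2p(x)+p(x-1)$. The first difference of the law of $U$ has $\ell_1$ norm $2/\sigma$, so $\|\Delta^2p\|_1\le4/\sigma^2$. Moreover,
$$c_{s,x}(p)=-\tfrac12\sum_{|t|<s}(s-|t|)\,\Delta^2p(x+t).$$
For fixed $s$ these summation windows are disjoint, so $\sum_x|c_{s,x}(p)|\le2s/\sigma^2$. Hence
$$\|Sp\|_1\le\frac1\sigma+\sum_{s<R}\frac{2\sqrt{Rs}}{\sigma^2}\le\frac{6R}{\sigma^2}.$$

**General dimension.** Take the coordinates of $S^{\otimes d}$, omitting those that vanish on all of $\mathbb R^\Omega$. A $\sigma$-smooth law is a mixture of products of the one-dimensional laws just considered. Its image therefore has $\ell_1$ norm at most $(6R/\sigma^2)^d$.

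Applying (6) in each variable in turn gives (b). Applying (7) in one variable and (6) in the others gives
$$|g(x)-g(y)|\lesssim\|S^{\otimes d}g\|_\infty\sqrt{|x-y|/R}$$
when $x,y$ differ in one coordinate, and hence for all $x,y$. This proves (c) for $s\le R$.

To complete $T_R$, append the coordinate
$$R^{-d}\sqrt{R/s}\,\sum_{x\in Q}g(x)$$
for every dyadic cube $Q\subseteq\Omega$ of side $s\ge R$. For a probability law, these coordinates add $O(R^{-d})$ to the $\ell_1$ norm. Since $\sigma\le R$, (a) still holds. For $s\geq R$ they give
$$\|E_sg\|_\infty\le(R/s)^{d-1/2}\|T_Rg\|_\infty,$$
which proves the rest of (c). ∎

## 4. The upper bound

For $1\le j\le J$, let $\xi_j$ be the sum of two uniform random points of $\{0,\dots,2^j-1\}^d$, with all choices independent. Define
$$Y_j(v)=\sum_{i=1}^j\lfloor\varphi_i(v)\xi_i\rfloor,\qquad Y_0(v)=0,$$
where floors are taken coordinatewise. If $v$ is padded at a level $i\le j$, then the law of $Y_j(v)$ is $2^i$-smooth.

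**Proposition 8.** There are a map $f:V\to\Omega$ with Lipschitz constant $\lesssim J+\log n$, and functions $F_0,\dots,F_J$ on $\Omega$, such that
$$F_0(y)=|f^{-1}(y)|,\qquad F_J(y)=\sum_v\Pr(Y_J(v)=y),$$
and
$$\|T_{2^J}F_J\|_\infty\lesssim n2^{-Jd},\qquad\|T_{2^j}(F_{j-1}-F_j)\|_\infty\lesssim D\quad(1\le j\le J).\tag{8}$$
Consequently,
$$\max_y|f^{-1}(y)|\lesssim n2^{-Jd}+DJ.\tag{9}$$

*Proof.* By (2) and Lemma 7(a), the image under $T_{2^J}$ of the law of $Y_J(v)$ has $\ell_1$ norm $\lesssim2^{-Jd}w_{J+1}(v)$. Summing over $v$ and using (4) proves the first bound in (8).

We define maps $x_J,\dots,x_0:V\to\mathbb Z^d$, starting from $x_J=0$, and put
$$F_j(y)=\sum_v\Pr\big(x_j(v)+Y_j(v)=y\big).$$
Suppose $x_j$ is defined. For $C\in\mathcal P_j$ and $a\in\operatorname{supp}\xi_j$, let
$$g_{C,a}(y)=\sum_{v\in C}\Pr\big(x_j(v)+\lfloor\varphi_j(v)a\rfloor+Y_{j-1}(v)=y\big).$$
Then $F_j=\sum_C\mathbb E\,g_{C,\xi_j}$. All these functions are supported in $\Omega$, since level $i$ contributes between $0$ and $2^{i+1}-2$ to each coordinate.

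Let $i$ be the largest level below $j$ at which $v$ is padded. The summand of $g_{C,a}$ belonging to $v$ is $2^i$-smooth, and (2) gives
$$(2^j/4^i)^d=4^d\,2^{-jd}w_j(v).$$
By Lemma 7(a) and (4), for every $C$ and every $a$,
$$\|T_{2^j}g_{C,a}\|_1\lesssim2^{-jd}w_j(C)\lesssim D.$$
Apply Lemma 6 to the random vectors $T_{2^j}g_{C,\xi_j}$, for $C\in\mathcal P_j$. It selects values $a_{j,C}\in\operatorname{supp}\xi_j$ such that
$$\Big\|T_{2^j}\Big(\sum_Cg_{C,a_{j,C}}-F_j\Big)\Big\|_\infty\lesssim D.$$
For $v\in C$ set
$$x_{j-1}(v)=x_j(v)+\lfloor\varphi_j(v)a_{j,C}\rfloor.$$
Then $F_{j-1}=\sum_Cg_{C,a_{j,C}}$, which proves (8).

Let $f=x_0$. Summing (8) with Lemma 7(b) gives (9). Finally, property 2 of Lemma 5, applied in each coordinate, gives
$$|f(u)-f(v)|\le\sum_{j=1}^J\Big(1+8\big(q_j(u)+q_j(v)\big)\operatorname{dist}(u,v)\Big).$$
Distinct points are at distance at least 1, so (5) gives the Lipschitz bound. ∎

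For graph metrics, fixed $d$ and $J=O(\log n)$, this construction takes deterministic polynomial time. The set $\Omega$ and the supports of the $\xi_j$ have polynomial size. All laws are computed exactly by convolution, with polynomial bit length. The square roots in $T_R$ may be rounded to powers of two, which affects only constants.

**Proof of Theorem 1.** Compute $D=\max_{v,\,r\ge1}|B(v,r)|/r$. A ball of radius $r$ induces a subgraph of diameter at most $2r$. A subgraph of diameter $r$ lies in a ball of radius $r$. Hence
$$D\le3\beta(G),\qquad\beta(G)\le\lceil D\rceil.\tag{10}$$

Lay out the components one after another. For each nontrivial component, apply Proposition 8 with $d=1$ and $J=\max\{1,\lceil\log(n/D)\rceil\}$. Order its vertices by $f$, breaking ties arbitrarily. An edge spans $O(\log n)$ values of $f$, and each value is taken $O(DJ)$ times. So the layout has bandwidth $O(DJ\log n)$, and (10) completes the proof. ∎

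**Proof of Theorem 3(a).** Take $J=\lceil\log n\rceil$. By (9), all fibres of $f$ have at most $k^d$ points, for some integer $k\lesssim(D\log n)^{1/d}$. Map each fibre $f^{-1}(y)$ injectively into $ky+\{0,\dots,k-1\}^d$. The resulting injection has Lipschitz constant at most $k(\operatorname{Lip}f+1)\lesssim k\log n$. ∎

## 5. Bijections onto the grid

We prove Theorem 3(b). For $d=1$ it follows from (a) by closing the gaps in the image, so assume $d\ge2$. We use the following published result, also stated in [Dy, Section 3].

**Lemma 9 (Rivière and Ye [RY]).** Let $0<\eta\le\alpha\le1-\eta$. There is a Lipschitz homeomorphism $\Phi$ of $[0,1]^d$ such that:

* $\Phi$ is the identity on the boundary;
* its Jacobian is almost everywhere $2\alpha$ on $\{x_d\le1/2\}$ and $2(1-\alpha)$ on $\{x_d\ge1/2\}$;
* $\operatorname{Lip}(\Phi-\mathrm{id})\le C(d,\eta)\,|1-2\alpha|$.

Let $K$ be a sufficiently large constant depending on $d$. If $n<2^dKD\log n$, any bijection works, because the grid has diameter less than $N\lesssim(D\log n)^{1/d}$. Otherwise choose $J\ge1$ so that
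$$KD\log n\le\mu:=n2^{-Jd}<2^dKD\log n.$$
Then $J\le\log n$. Apply Proposition 8, and put $M=2^{J-1}$.

**Step 1: folding.** Define $\theta:\mathbb Z\to\{0,\dots,M-1\}$ to have period $2M$, with
$$\theta(x)=\theta(2M-1-x)=x\qquad(0\le x<M).$$
Apply $\theta$ coordinatewise. This map is 1-Lipschitz. It sends each of the $8^d$ dyadic cubes of side $M$ in $\Omega$ onto $Q_0=\{0,\dots,M-1\}^d$, by an isometry that preserves dyadic cubes.

For $g$ on $\Omega$, define $\hat g$ on $Q_0$ by $\hat g(y)=\sum_{\theta(x)=y}g(x)$. The bounds in Lemma 7(b), and in Lemma 7(c) for $s<M$, remain valid with $\hat g$ on the left, at the cost of a factor $8^d$.

Let $\rho=\hat F_0$, so that $\rho(y)$ counts the points $v$ with $\theta(f(v))=y$. If $v$ is padded at level $J$, then $Y_J(v)$ is uniform modulo $2M$, so $\theta(Y_J(v))$ is uniform on $Q_0$. At least $3n/4$ points are padded at that level. Therefore $\hat F_J\ge\frac34nM^{-d}\ge\mu$ everywhere. By (8) and Lemma 7(b), if $K$ is large enough,
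$$\rho\ge\mu-O_d(DJ)\ge\mu/2.\tag{11}$$

For powers of two $s<M$, put $\eta_s=\|E_s\rho-E_{2s}\rho\|_\infty$. For each $R$, the factors $\min\{s/R,R/s\}^{1/2}$ have bounded sum over $s$. Thus (8) and Lemma 7(c) give
$$\sum_{s<M}\eta_s\lesssim\mu+DJ\lesssim\mu.\tag{12}$$

**Step 2: equalizing the density.** Regard $\rho$ as a function on $[0,M]^d$ that is constant on each unit cell $y+[0,1)^d$. Subdivide $[0,M]^d$ into unit cells in rounds. To pass from cubes of side $2s$ to cubes of side $s$, use $d$ rounds, each bisecting every current box in one coordinate direction.

Consider a box bisected in one of these $d$ rounds. Both halves are unions of dyadic cubes of side $s$ inside a single dyadic cube of side $2s$. So the averages of $\rho$ on the halves differ by at most $2\eta_s$. By (11), both averages are at least $\mu/2$. If $\alpha$ is the fraction of the box's mass in its first half, it follows that
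$$|1-2\alpha|\le2\eta_s/\mu.$$
By (12) the ratio of the two averages is $O_d(1)$, so $\alpha$ is bounded away from 0 and 1 in terms of $d$.

The box has aspect ratio at most 2. After an affine change of coordinates, Lemma 9 gives a homeomorphism of the box that fixes its boundary and has Lipschitz constant $1+O_d(\eta_s/\mu)$. On each half it multiplies volumes by
$$\frac{\text{average of $\rho$ on that half}}{\text{average of $\rho$ on the box}}.$$
The maps of one round glue to a homeomorphism of $[0,M]^d$ with the same Lipschitz bound.

Compose the maps of all rounds, applying the finest round first. By (12), the composition has Lipschitz constant $O_d(1)$. The maps of finer rounds preserve both halves of every coarser box, so the volume factors telescope. The cell at $y$ is therefore sent to a set of volume $\rho(y)M^d/n$.

After scaling by $N/M$, we obtain a homeomorphism $\Psi:[0,M]^d\to[0,N]^d$ with
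$$\operatorname{Lip}\Psi\lesssim N/M=2\mu^{1/d}.$$
The sets $A_y=\Psi(y+[0,1)^d)$ are disjoint, have volume $\rho(y)$, and have diameter $\lesssim\mu^{1/d}$.

**Step 3: matching.** Join $v\in V$ to each unit cell of $[0,N]^d$ that meets $A_{\theta(f(v))}$. For any $W\subseteq V$, the union of the sets $A_{\theta(f(v))}$ over $v\in W$ has volume at least $|W|$. It therefore meets at least $|W|$ cells.

Identify the cells with $\{1,\dots,N\}^d$. Hall's theorem gives a bijection $h$ from $V$ onto this grid with
$$|h(v)-\Psi(\theta(f(v)))|\lesssim\mu^{1/d}.$$
Since distinct points of $V$ are at distance at least 1,
$$\operatorname{Lip}h\lesssim\mu^{1/d}(\operatorname{Lip}f+1)\lesssim(D\log n)^{1/d}\log n.\qquad∎$$

## 6. The lower bound

We prove Theorem 2. Let $k$ be a large integer, and put $m=2^k$ and $D=m/k$. We build a graph of local density $O(D)$ in about $k/\log k$ stages. Each stage forces $\Omega(m)$ further edges to cross one common point of the layout.

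### Subdivided expanders

There is an absolute constant $\gamma_0>0$ such that, for large even $m$, some cubic graph $H$ on $m$ vertices has at least $\gamma_0|X|$ edges leaving every set $X$ with $|X|\le m/2$ [Bo]. Such a graph has diameter $O(k)$. With $\gamma=\min\{1/6,\gamma_0/18\}$, it has the following property.

> **(E)** Any two sets $P,Q$ of at least $m/3$ vertices are joined by at least $\gamma m$ vertex-disjoint paths, where one-vertex paths are allowed.

Indeed, suppose that $Z$ meets all $P$–$Q$ paths and $|Z|<m/6$. The components of $H-Z$ meeting $P$, and those meeting $Q$, form two disjoint sets of more than $m/6$ vertices each. At most $3|Z|$ edges leave the smaller set, so $|Z|\ge\gamma_0m/18$. Menger's theorem now gives (E).

Let $H_\ell$ be obtained by inserting $2\ell$ vertices into each edge of $H$. It is partitioned into $m$ connected *spiders*, each consisting of an original vertex and three legs of $\ell$ vertices. In particular, $3m\ell<|V(H_\ell)|\le4m\ell$. We claim that
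$$|B_{H_\ell}(v,r)|\le4Dr\qquad(r\ge1).\tag{13}$$
For $r\ge\ell k$ this follows from the total size. For $1\le t\le\ell k$, at most $3\cdot2^{\lceil t/(2\ell+1)\rceil}\le6\sqrt m$ nonbacktracking walks of length $t$ start at $v$. So for $r\le\ell k$ the ball has at most $7\sqrt m\,r\le4Dr$ vertices.

### The construction

Let $G_0$ be a single root vertex. To construct $G_j$, put
$$s=k^{6j},\qquad\ell=10ks,\qquad\Lambda=2k^4\ell=20k^5s.$$
Take a path $x_0\dots x_\Lambda$, called the *spine*, with root $x_0$. Make two kinds of attachments.

* For each $i\in[0,\Lambda]$ divisible by $s$, join $x_i$ to the root of a new copy of $G_{j-1}$ by a path of length $s$, called a *tether*.
* For each $i\in[0,\Lambda]$ with $i\equiv1\pmod{\ell k}$, join $x_i$ by an edge to a degree-two vertex of a new copy of $H_\ell$. Call these $2k^3$ copies the *blobs* of this stage.

No spine vertex receives both attachments. Thus $G_j$ is connected, has maximum degree 3, and its root has degree 2. For large $k$,
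$$\operatorname{diam}G_j\le k^{6(j+1)},\qquad|V(G_j)|\le Dk^{6(j+1)}.\tag{14}$$
Indeed, by induction $G_{j-1}$ has diameter at most $s$ and at most $Ds$ vertices. So $G_j$ has diameter at most $\Lambda+2\ell k^2\le k^6s$, and its number of vertices is at most
$$(\Lambda+1)+(\Lambda/s+1)(s+Ds)+4D\Lambda\le10D\Lambda\le Dk^6s.$$

**Lemma 10.** Every ball of radius $r\ge1$ in $G_j$ has at most $(28D+3j)r$ vertices.

*Proof.* We use induction; the case $j=0$ is trivial. Each blob and each copy of $G_{j-1}$ is attached through a single vertex. A ball of radius $r$ therefore meets it in a subset of one of its own balls of radius $r$.

Suppose that $2r<s$ and the ball meets a copy of $G_{j-1}$. Then the ball lies in that copy and its tether. The tether contributes at most $2r+1\le3r$ vertices, and induction applies.

In all other cases, count as follows.

* The spine contributes at most $2r+1$ vertices. At most $2r/s+1$ tethers are met, each in at most $\min\{s,2r+1\}$ interior vertices. Together these give at most $6r+2\le8Dr$ vertices.
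* Copies of $G_{j-1}$ are met only if $2r\ge s$. At most $4r/s$ are then met, contributing at most $4Dr$ vertices.
* If $2r<\ell k$, at most one blob is met, and (13) applies. Otherwise at most $4r/(\ell k)$ blobs are met. In either case they contribute at most $16Dr$ vertices.

The total is at most $28Dr$. ∎

**Lemma 11.** Let $j\ge1$, and let $\pi:V(G_j)\to\mathbb Z$ be an injection in which every edge has length at most $b=mk$. Then there are a point $z\in\mathbb Z+\frac12$ and at least $\gamma mj$ vertex-disjoint edges that each have one end on either side of $z$.

*Proof.* Let $\Sigma$ be the smallest real interval containing the image of the spine.

*Some blob is mapped into $\Sigma$.* A blob together with its spine neighbour has diameter at most $\ell k^2$. If the blob is not mapped into $\Sigma$, its whole image therefore lies within $b\ell k^2=m\ell k^3$ of an endpoint of $\Sigma$. There are at most $4m\ell k^3+2$ such positions. The blobs have more than $6m\ell k^3$ vertices in total, so some blob is mapped into $\Sigma$. Fix it.

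*This blob crosses a long interval many times.* Let $X$ and $Y$ be its first and last $\lceil|V(H_\ell)|/3\rceil$ vertices in the layout. The interval
$$I=[\max\pi(X),\ \min\pi(Y)]\subseteq\Sigma$$
has length at least $m\ell=10sb$. Each of $X$ and $Y$ meets at least $m/3$ spiders. Apply (E) to the two corresponding subsets of $V(H)$, and take the union of the spiders along each resulting path. This gives at least $\gamma m$ disjoint connected subgraphs of the blob, each meeting both $X$ and $Y$. Hence every half-integer in $I$ is crossed by at least $\gamma m$ disjoint edges of the blob. This proves the case $j=1$.

*Some copy of $G_{j-1}$ is mapped into $I$.* The midpoint of $I$ lies in $\Sigma$, so some spine vertex is mapped within $b$ of it. An entire copy of $G_{j-1}$ lies within graph distance $3s$ of that vertex. This copy is mapped within $4sb$ of the midpoint, and hence into $I$.

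For $j>1$, induction gives a half-integer $z$ crossed by at least $\gamma m(j-1)$ disjoint edges of this copy. Necessarily $z\in I$, so the blob supplies at least $\gamma m$ more. ∎

**Proof of Theorem 2.** Given large $n$, take $k=\lfloor(\log n)/8\rfloor$ and $j=\lfloor k/\log k\rfloor$. By (14),
$$|V(G_j)|\le2^kk^{6j+6}\le2^{7k}k^6\le n.$$
Attach a path at the root to obtain a graph $G$ with exactly $n$ vertices and maximum degree 3. This adds at most $3r$ to the bound in Lemma 10. By (10), $\beta(G)\le32D$ for large $k$.

If $t$ disjoint edges cross a half-integer, their left ends occupy distinct positions, so one of them has length at least $t$. Lemma 11 therefore gives
$$\operatorname{bw}(G)\ge\min\{mk,\gamma mj\}=\gamma mj.$$
Consequently,
$$\frac{\operatorname{bw}(G)}{\beta(G)}\ge\frac{\gamma jk}{32}=\Omega\Big(\frac{\log^2n}{\log\log n}\Big).\qquad∎$$

## 7. Further consequences and open questions

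**Grid layouts.** If a graph has an injective layout in $\mathbb Z^d$ with all edges of length at most $b$, then each component has growth $((3b)^d,d)$. Theorem 3(a) therefore gives an $O_d(\log^{1+1/d}n)$-approximation for minimizing the longest edge over such layouts. For $d=2$ this is $O(\log^{1.5}n)$; compare Vempala's $O(\log^{3.5}n)$ for two-dimensional grid layout [Ve].

**Planar graphs.** Distel et al. [DDJMMW] show that, for every $D\ge1$, deleting $O(n\log n/D)$ vertices from an $n$-vertex planar graph leaves local density $O(D)$. Take $D=\sqrt{n/\log n}$ and apply Theorem 1. Then deleting $O(\sqrt n\log^{3/2}n)$ vertices leaves bandwidth $O(\sqrt n\log^{3/2}n)$. This improves their bound $O(\sqrt n\log^2n)$ for embedding planar graphs in blowups of fans.

**What remains open.** A factor $\log\log n$ separates Theorems 1 and 2. For trees, the largest ratio $\operatorname{bw}/\beta$ now lies between $\Omega(\log n)$ and $O(\log^2n)$. We do not claim that the exponent in Corollary 4 is optimal.
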